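\documentclass[12pt,reqno,centertags]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathsf E}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ri}{\mathrm i}
\newcommand{\lal}{\langle}
\newcommand{\ral}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}

\newtheorem{introtheorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{hypo}[lem]{Hypothesis}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Riccati equation and a sharp $\sin\Theta$ theorem]
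{On the best constant in the solvability condition for the operator Riccati equation and a sharp $\sin\Theta$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47A55, 47A15; Secondary 47A62, 47B15}
\keywords{Operator Riccati equation, graph subspaces, subspace perturbation problem, functions with a spectral gap}

\begin{abstract}
Let $A$ and $C$ be self-adjoint operators whose spectra are at distance $d>0$ and may interlace arbitrarily. We prove that the Riccati equation $XA-CX+XBX=B^*$ has a bounded solution whenever $\|B\|\le\frac{\sqrt3}{2}d$, and that the constant $\sqrt3/2$ cannot be increased. This confirms a conjecture of Kostrykin, Makarov, and Motovilov. We also solve the subspace perturbation problem: a self-adjoint perturbation $W$ with $\|W\|<d/2$ rotates the spectral subspace of a spectral component isolated by the distance $d$ through an angle of at most $\pi\|W\|/(2d)$, and this bound is sharp. Both results rest on a sharp $\sin\Theta$ theorem for arbitrary separated sets.
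\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the solvability of the operator Riccati equation
\begin{equation}\label{Ric}
XA-CX+XBX=B^*,
\end{equation}
whose coefficients are the entries of the self-adjoint block operator matrix
\begin{equation}\label{H}
H=\begin{pmatrix}A&B\\B^*&C\end{pmatrix}
\end{equation}
on $\cH=\cH_A\oplus\cH_C$. The self-adjoint operators $A$ and $C$ may both be unbounded, and $B:\cH_C\to\cH_A$ is bounded. A bounded operator $X:\cH_A\to\cH_C$ solves \eqref{Ric} exactly when its graph $\cG(X)$ reduces $H$. In that case $\|X\|$ is the tangent of the maximal angle between $\cG(X)$ and $\cH_A$.

Suppose that
\[
d=\dist(\sigma(A),\sigma(C))>0.
\]
How large $B$ may be depends on the mutual position of the two spectra. If one of them lies to the left of the other, every bounded $B$ is admissible \cite{DK,AL}. If $\sigma(A)$ lies in a finite gap of $\sigma(C)$, the main theorem of Kostrykin, Makarov, and Motovilov in \cite{KMM05} provides a bounded solution for $\|B\|<\sqrt2\,d$, and $\sqrt2$ is optimal. The sharp bound $\|X\|\le\|B\|/d$ for that case was established in \cite{MoSe,AM12}; for recent estimates in symmetric norms see \cite{BM}.

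Without an assumption on the position of the spectra, one asks for the largest constant $c_{\rm best}$ such that
\begin{equation}\label{cbest}
\|B\|<c_{\rm best}\,d
\end{equation}
guarantees a bounded solution. By \cite{AMM}, $1/\pi\le c_{\rm best}\le\sqrt2$. In \cite{KMM07} it was shown that the gaps between $\sigma(A)$ and $\sigma(C)$ stay open for $\|B\|<\frac{\sqrt3}{2}d$. It was conjectured there that, under the same condition, the perturbed spectral subspace is the graph of a bounded operator. The conjecture $c_{\rm best}=\sqrt3/2$ is recorded in \cite[Section~1]{KMM05}. The lower bound for $c_{\rm best}$ was raised to $0.5032\ldots$ in \cite{KMM07}, to $0.6759\ldots$ in \cite{MS}, and to $0.6940\ldots$ by Seelmann \cite{S16}. The last value is the best one known to us, and we know of no improvement of the upper bound $\sqrt2$.

Our \emph{first principal result} proves both conjectures. We write $\cO_r(S)$ for the open $r$-neighborhood of a set $S\subset\R$.

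\begin{introtheorem}\label{thm:1}
Let $A$ and $C$ be self-adjoint, let $d=\dist(\sigma(A),\sigma(C))>0$, and let $B$ be bounded.
\smallskip

(i) If $\|B\|<\frac{\sqrt3}{2}d$, then the spectral subspace of $H$ associated with $\cO_{d/2}(\sigma(A))$ is the graph of a bounded solution $X$ to \eqref{Ric}, and
\begin{equation}\label{Xall}
\|X\|\le\tan\left(\frac\pi2\sqrt{\frac14+\frac{\|B\|^2}{d^2}}\right).
\end{equation}
For $\|B\|\le d/2$ one has the sharp estimate
\begin{equation}\label{Xsharp}
\|X\|\le\tan\frac{\pi\|B\|}{2d}.
\end{equation}

(ii) There is an absolute constant $M$ such that \eqref{Ric} has a solution with $\|X\|\le M$ whenever $\|B\|\le\frac{\sqrt3}{2}d$. If the last inequality is strict, the solution from part (i) has this property.
\smallskip

(iii) For every $c>\sqrt3/2$ there are bounded $A$, $B$, $C$ with $d>0$ and $\|B\|<cd$ for which \eqref{Ric} has no bounded solution.
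\smallskip

In particular, $c_{\rm best}=\sqrt3/2$.
\end{introtheorem}

Part (iii) excludes all bounded solutions, whether or not they are associated with the component $\sigma(A)$. We do not determine the optimal bound for $\|X\|$ in the range $d/2<\|B\|\le\frac{\sqrt3}{2}d$; see Remark \ref{open}.

Our \emph{second principal result} concerns perturbations that need not be off-diagonal. Let the spectrum of a self-adjoint operator consist of two parts at distance $d$. The subspace perturbation problem \cite{KMM03} asks whether a perturbation of norm less than $d/2$ always moves the corresponding spectral projections by less than $1$ in norm. This was proved with $1/2$ replaced by $2/(2+\pi)$ in \cite{KMM03}. After improvements in \cite{MS,AM13}, the constant $0.4548\ldots$ was reached in \cite{S18}. We obtain the whole range, together with the optimal bound.

\begin{introtheorem}\label{thm:2}
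Let $T$ be self-adjoint with $\sigma(T)=S_0\cup S_1$ and $\dist(S_0,S_1)\ge d>0$. Let $W$ be bounded and self-adjoint with $\|W\|<d/2$. Then
\begin{equation}\label{PQ}
\bigl\|\EE_T(S_0)-\EE_{T+W}(\cO_{d/2}(S_0))\bigr\|\le\sin\frac{\pi\|W\|}{2d}<\frac{\sqrt2}{2}.
\end{equation}
The first inequality is sharp for every value of $\|W\|/d\in[0,1/2)$.
\end{introtheorem}

Both theorems are derived from the following $\sin\Theta$ theorem.

\begin{introtheorem}\label{thm:3}
Let $T$ be self-adjoint, let $W$ be bounded and self-adjoint, and let $S,S'\subset\R$ be Borel sets with $\dist(S,S')\ge\delta>0$. If $\|W\|\le\delta$, then
\begin{equation}\label{sin}
\|\EE_T(S)\EE_{T+W}(S')\|\le\sin\frac{\pi\|W\|}{2\delta}.
\end{equation}
This is sharp for every value of $\|W\|/\delta\in[0,1]$.
\end{introtheorem}

The classical estimate \cite{BDM,BDK,McE} has $\pi\|W\|/(2\delta)$ in place of its sine, and carries no information once $\|W\|\ge2\delta/\pi$.

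The proofs consist of three steps.
\begin{itemize}
\item Theorem \ref{thm:3} is reduced to a nonlinear version of Bohr's inequality for functions whose Fourier spectrum avoids $(-1,1)$. We prove it by counting the zeros of the difference between the given function and an extremal one. H\"ormander \cite{Hor} used this method for the linear inequality. The count rests on the Sturm--Hurwitz argument (see \cite{EN}).
\item Theorem \ref{thm:2} follows by the reflection device of Davis and Kahan \cite{DK}, which was applied to arbitrary separated sets in \cite{S14} (see also \cite{AM13}).
\item For Theorem \ref{thm:1} we sort the gaps between $\sigma(A)$ and $\sigma(C)$ by orientation. Shifting $A$ and $C$ by $d/2$ in opposite directions widens all gaps of one orientation to length at least $2d$, while the norm of the perturbation grows only to $(\|B\|^2+d^2/4)^{1/2}$. This is less than $d$ exactly when $\|B\|<\frac{\sqrt3}{2}d$. By Theorem \ref{thm:2}, each orientation then accounts for a rotation of less than $\pi/4$.
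\end{itemize}

Section \ref{sec:graph} collects preliminary facts. The estimates in Theorems \ref{thm:2} and \ref{thm:3} are proved in Section \ref{sec:sin}, and those in Theorem \ref{thm:1} in Sections \ref{sec:exist} and \ref{sec:norm}. Section \ref{sec:sharp} contains the proof of Theorem \ref{thm:1} (iii) and of all the sharpness assertions.

All Hilbert spaces are complex and separable. The spectral measure of a self-adjoint operator $T$ is denoted by $\EE_T$. We write $\re Y=(Y+Y^*)/2$ for a bounded operator $Y$, and $P^\perp=I-P$ for an orthogonal projection $P$. A \emph{symmetry} is a self-adjoint unitary operator.

\section{Graph subspaces and spectral projections}\label{sec:graph}

The following hypothesis fixes the notation for the block problem.

\begin{hypo}\label{hyp}
Let $A$ and $C$ be self-adjoint operators in nonzero Hilbert spaces $\cH_A$ and $\cH_C$, and let $B:\cH_C\to\cH_A$ be bounded. On $\cH=\cH_A\oplus\cH_C$ put
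\[
H_0=\begin{pmatrix}A&0\\0&C\end{pmatrix},\qquad
V=\begin{pmatrix}0&B\\B^*&0\end{pmatrix},\qquad H=H_0+V.
\]
Let $P$ be the orthogonal projection onto $\cH_A$, and let $J=2P-I$.
\end{hypo}

Thus $\|V\|=\|B\|$ and $JV=-VJ$. A bounded operator $X:\cH_A\to\cH_C$ is called a solution to \eqref{Ric} if $X\Dom(A)\subset\Dom(C)$ and \eqref{Ric} holds on $\Dom(A)$. For bounded $A$ this is the notion used in \cite{KMM05}. The next lemma is known (see \cite[Section 5]{AMM}); we include the short proof.

\begin{lem}\label{graph}
Assume Hypothesis \ref{hyp}. A bounded operator $X$ solves \eqref{Ric} if and only if $\cG(X)=\{f\oplus Xf:f\in\cH_A\}$ reduces $H$.
\end{lem}

\begin{proof}
Put $Z=A+BX$ on $\Dom(A)$ and fix $\tau>\|BX\|$, so that $Z\pm\ri\tau$ are bijective. If $X$ is a solution, then $H(f\oplus Xf)=Zf\oplus XZf$ for $f\in\Dom(A)$. Hence $\cG(X)$ is invariant under both operators $(H\pm\ri\tau)^{-1}$, and so it reduces $H$.

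Conversely, let $\cG(X)$ reduce $H$. Take $f\in\Dom(A)$ and put $h=(Z-\ri\tau)f$. Then $h\oplus Xh=(H-\ri\tau)(f'\oplus Xf')$ for some $f'\in\Dom(A)$ with $Xf'\in\Dom(C)$. The first component of this equality gives $f'=f$, and the second is \eqref{Ric} applied to $f$.
\end{proof}

For any two orthogonal projections $P$ and $Q$ one has
\begin{align}
\|P-Q\|&=\max\{\|Q^\perp P\|,\|QP^\perp\|\},\label{max}\\
(P-Q)^2&=\tfrac12\bigl(I-\re(JK)\bigr),\quad\text{where }J=2P-I,\ K=2Q-I.\label{JK}
\end{align}
Moreover, $\Ran Q$ is the graph of a bounded operator $X:\Ran P\to\Ran P^\perp$ if and only if $\|P-Q\|<1$, and then
\begin{equation}\label{tan}
\|X\|=\tan\arcsin\|P-Q\|;
\end{equation}
see \cite[Corollary 3.4]{KMMgeom}.

We shall use the following spectral enclosure (\cite[Theorem 1.3]{KMM07} and, for unbounded operators, \cite[Proposition 2.5.22]{Tre}). Under Hypothesis \ref{hyp} with $d=\dist(\sigma(A),\sigma(C))>0$,
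\begin{equation}\label{encl}
\dist(\lambda,\sigma(H_0))\le\sqrt{\|B\|^2+d^2/4}-d/2\qquad\text{for all }\lambda\in\sigma(H).
\end{equation}
The right-hand side is less than $d/2$ when $\|B\|<\frac{\sqrt3}{2}d$.

Finally, we record a standard fact on strong convergence.

\begin{lem}\label{strong}
Let self-adjoint operators $T_n$ converge to a self-adjoint operator $T$ in the strong resolvent sense. Let $f$ be a bounded function on $\R$, continuous outside a set $\Lambda$ without finite accumulation points. If $\EE_T(\Lambda)y=0$, then $f(T_n)y\to f(T)y$.
\end{lem}

\begin{proof}
For continuous $f$ this is \cite[Theorem VIII.20]{RS}. In general, choose a continuous function $0\le\eta\le1$ that vanishes near $\Lambda$ and satisfies $\|y-\eta(T)y\|<\eps$. Applying the continuous case to $f\eta$ and to $1-\eta$ gives $\limsup\|f(T_n)y-f(T)y\|\le2\eps\sup|f|$.
\end{proof}

\section{The $\sin\Theta$ theorem. Proof of Theorems 2 and 3}\label{sec:sin}

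For $w>0$ let $\mathcal T_w$ be the set of real trigonometric polynomials $g$ that have the form
\begin{equation}\label{poly}
g(t)=\sum_{|k|\ge N}c_ke^{\ri kt/N}\qquad\text{(a finite sum)}
\end{equation}
for some integer $N\ge1$ and satisfy
\begin{equation}\label{speed}
g'(t)^2\le w^2\bigl(1-g(t)^2\bigr),\qquad t\in\R.
\end{equation}
In particular, $|g|\le1$ for $g\in\mathcal T_w$.

\begin{lem}\label{bohr}
If $0<w<1$ and $g\in\mathcal T_w$, then $|g(t)|\le\sin(\pi w/2)$ for all $t$.
\end{lem}

\begin{proof}
Suppose not. After a translation and a change of sign, $g(0)>\sin(\pi w/2)$. Choose $u\in(w,1)$ such that $\sin(\pi u/2)$ is less than $g(0)$ and differs from each of the finitely many numbers $|g(k\pi)|$, $k\in\Z$. Let $q$ be the $2\pi$-periodic function given by
\[
q(t)=\sin\bigl(u(\pi/2-|t|)\bigr),\qquad|t|\le\pi.
\]
It has mean zero. Hence $h=g-q$ has period $2\pi N$ and is orthogonal over a period to $e^{\ri kt/N}$ for all $|k|<N$. By the choice of $u$, it has no zeros in $\pi\Z$, and $h(0)>0$.

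On $I_k=(k\pi,(k+1)\pi)$ we have $|q|<1$ and $q'=-(-1)^ku\sqrt{1-q^2}$. At a zero of $h$ in $I_k$, inequality \eqref{speed} gives $|g'|<|q'|$, and therefore
\begin{equation}\label{cross}
(-1)^kh'>0.
\end{equation}
Thus $h$ has at most one zero in each $I_k$, and it changes sign there. Since $h(0)>0$, a zero in $I_0$ would have $h'\le0$, and a zero in $I_{-1}$ would have $h'\ge0$. Both contradict \eqref{cross}.

Consequently, the zeros of $h$ in a period are sign changes $t_1,\dots,t_{2l}$ with $l\le N-1$. The function
\[
p(t)=\prod_{j=1}^{2l}\sin\frac{t-t_j}{2N}
\]
(equal to $1$ if $l=0$) is a linear combination of the $e^{\ri kt/N}$ with $|k|\le l$, so it is orthogonal to $h$. But $p$ has the same sign changes as $h$. Hence $hp$ has constant sign and is not identically zero, a contradiction.
\end{proof}

The next lemma connects the class $\mathcal T_w$ with operators.

\begin{lem}\label{approx}
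Let $T$, $W$, $S$, $S'$ be as in Theorem \ref{thm:3} with $\delta=1$, and put $T'=T+W$. For unit vectors $x\in\Ran\EE_T(S)$ and $y\in\Ran\EE_{T'}(S')$ let
\begin{equation}\label{g}
g(t)=\re\lal e^{\ri tT}x,e^{\ri tT'}y\ral.
\end{equation}
Then $g$ is the pointwise limit, as $N\to\infty$, of functions $g_N\in\mathcal T_{w_N}$ with $w_N=\|W\|+2/N$.
\end{lem}

\begin{proof}
Put $T_N=\lfloor NT\rfloor/N$ and $T_N'=\lfloor NT'\rfloor/N$. These operators have domain $\Dom(T)$ and differ from $T$ and $T'$, respectively, by at most $1/N$ in norm. For large $N$ let $x_N$ and $y_N$ be the normalizations of $\EE_T([-N,N])x$ and $\EE_{T'}([-N,N])y$. Define
\[
z(t)=e^{-\ri tT_N'}e^{\ri tT_N}x_N,\qquad g_N(t)=\re\lal z(t),y_N\ral.
\]
Then $g_N\to g$ pointwise. The function $g_N$ is a trigonometric polynomial whose frequencies have the form $\pm(\lfloor Ns\rfloor-\lfloor Ns'\rfloor)/N$ with $s\in S$ and $s'\in S'$. Since $|s-s'|\ge1$ implies $|\lfloor Ns\rfloor-\lfloor Ns'\rfloor|\ge N$, it has the form \eqref{poly}.

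Further, $\|z\|=1$, $\re\lal z',z\ral=0$, and $\|z'\|\le\|T_N-T_N'\|\le w_N$. Therefore
\[
|g_N'|=|\re\lal z',y_N-g_Nz\ral|\le w_N\|y_N-g_Nz\|=w_N\sqrt{1-g_N^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of estimate \eqref{sin}]
By scaling, let $\delta=1$. The case $\|W\|=1$ is trivial. If $\|W\|<1$, Lemmas \ref{bohr} and \ref{approx} at $t=0$ give $\re\lal x,y\ral\le\sin(\pi\|W\|/2)$ for all unit vectors $x\in\Ran\EE_T(S)$ and $y\in\Ran\EE_{T+W}(S')$. This is \eqref{sin}.
\end{proof}

\begin{proof}[Proof of estimate \eqref{PQ}]
For $0\le\tau\le1$ put
\[
P=\EE_T(S_0),\qquad Q_\tau=\EE_{T+\tau W}(\cO_{d/2}(S_0)),\qquad K_\tau=2Q_\tau-I.
\]
The spectrum of $T+\tau W$ lies in the closed $\|W\|$-neighborhoods of $S_0$ and $S_1$, which are at distance at least $d-2\|W\|>0$. By \eqref{sin} and \eqref{max}, $Q_\tau$ is norm continuous in $\tau$.

The symmetry $K_\tau$ commutes with $T+\tau W$. Hence it preserves $\Dom(T)$, and
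\[
K_\tau TK_\tau=T+\tau(W-K_\tau WK_\tau).
\]
This is a perturbation of $T$ of norm at most $2\|W\|<d$, and its spectral projection for $S_1$ is $K_\tau P^\perp K_\tau$. Put $\alpha=\pi\|W\|/d<\pi/2$. Then \eqref{sin} yields
\[
\|PK_\tau P^\perp\|=\|P\,K_\tau P^\perp K_\tau\|\le\sin\alpha.
\]
With $J=2P-I$ we have $\re(JK_\tau)=PK_\tau P-P^\perp K_\tau P^\perp$. Since $K_\tau^2=I$, it follows that
\[
\bigl(\re(JK_\tau)\bigr)^2=I-PK_\tau P^\perp K_\tau P-P^\perp K_\tau PK_\tau P^\perp\ge(\cos^2\alpha)I.
\]
So the spectrum of $\re(JK_\tau)$ avoids $(-\cos\alpha,\cos\alpha)$ for every $\tau$. This self-adjoint operator is norm continuous in $\tau$ and equals $I$ at $\tau=0$. Therefore
\begin{equation}\label{ReJK}
\re(JK_1)\ge\cos\frac{\pi\|W\|}{d}\,I.
\end{equation}
By \eqref{JK} this is equivalent to the first inequality in \eqref{PQ}.
\end{proof}

\begin{rem}
Theorem \ref{thm:3} gives a counterpart, for arbitrary position of the spectra, of the $\tan\Theta$ theorem \cite[Theorem 2]{KMM05}. If $X$ is a bounded solution to \eqref{Ric} and $\delta=\dist(\sigma(H|_{\cG(X)}),\sigma(C))>\|B\|$, then
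\[
\|X\|\le\tan\frac{\pi\|B\|}{2\delta}.
\]
Indeed, if $Q$ projects onto $\cG(X)$, then $\|P^\perp Q\|=\|X\|(1+\|X\|^2)^{-1/2}$, and \eqref{sin} applies to $H_0$ and $H$.
\end{rem}

\section{An existence result. Proof of Theorem 1 (i)}\label{sec:exist}

In this section and the next we assume Hypothesis \ref{hyp} and, by scaling, that $\dist(\sigma(A),\sigma(C))=1$.

Call an interval $(a,b)$ a \emph{separating gap} if it does not meet $\sigma(H_0)$, one of its end points lies in $\sigma(A)$, and the other lies in $\sigma(C)$. Let $\Lambda_+$ be the set of midpoints of the separating gaps with $a\in\sigma(A)$, and $\Lambda_-$ the set of midpoints of those with $a\in\sigma(C)$. Separating gaps are disjoint and have length at least $1$, so $\Lambda=\Lambda_+\cup\Lambda_-$ has no finite accumulation points.

There is a separating gap between any point of $\sigma(A)$ and any point of $\sigma(C)$. Hence each component of $\R\setminus\Lambda$ meets exactly one of the two spectra, and adjacent components meet different ones. Let $\chi=1$ on the components that meet $\sigma(A)$ and $\chi=-1$ on the others. Then $\chi(H_0)=J$. We factor
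\[
\chi=\chi_+\chi_-\quad\text{on }\R\setminus\Lambda,
\]
where $\chi_\pm$ takes values in $\{1,-1\}$, is locally constant on $\R\setminus\Lambda_\pm$, and changes sign at every point of $\Lambda_\pm$. The operators $J_\pm=\chi_\pm(H_0)$ are commuting symmetries with $J_+J_-=J$.

Now decompose $H$ in two ways:
\begin{equation}\label{split}
H=H_\pm+V_\pm,\qquad H_\pm=H_0\mp\tfrac12J,\qquad V_\pm=V\pm\tfrac12J.
\end{equation}
Since $J$ and $V$ anticommute, $V_\pm^2=V^2+\frac14I$. Thus
\[
\|V_\pm\|=r,\qquad\text{where }r=\sqrt{\|B\|^2+1/4}.
\]

\begin{lem}\label{widen}
One has $\dist(\lambda,\sigma(H_\pm))\ge1$ for all $\lambda\in\Lambda_\pm$, and $\chi_\pm(H_\pm)=J_\pm$. If $\tau\ge0$ and $\tau r<1$, then $\Lambda_\pm$ lies in the resolvent set of $H_\pm+\tau V_\pm$, and
\begin{equation}\label{quarter}
\re\bigl(J_\pm\,\chi_\pm(H_\pm+\tau V_\pm)\bigr)\ge\cos\frac{\pi\tau r}{2}\,I.
\end{equation}
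\end{lem}

\begin{proof}
We treat the upper sign; the other case follows by exchanging $A$ and $C$. Here $H_+=(A-\frac12)\oplus(C+\frac12)$. Let $\lambda\in\Lambda_+$ be the midpoint of the separating gap $(a,b)$, so that $a\in\sigma(A)$, $b\in\sigma(C)$, $a\le\lambda-\frac12$, and $b\ge\lambda+\frac12$. Then
\[
\sigma(A)\subset(-\infty,a]\cup[b+1,\infty),\qquad
\sigma(C)\subset(-\infty,a-1]\cup[b,\infty).
\]
When $\sigma(A)$ is shifted by $-\frac12$ and $\sigma(C)$ by $+\frac12$, every spectral point therefore stays on its side of $\lambda$ and ends at distance at least $1$ from $\lambda$. This proves the first two assertions.

It follows that the sets
\[
S_0=\{s\in\sigma(H_+):\chi_+(s)=1\},\qquad S_1=\sigma(H_+)\setminus S_0
\]
are at distance at least $2$. Also, $\chi_+=1$ on $\cO_1(S_0)$ and $\chi_+=-1$ on $\cO_1(S_1)$. If $\tau r<1$, these two neighborhoods cover the spectrum of $H_++\tau V_+$, and they do not meet $\Lambda_+$. Now \eqref{quarter} is \eqref{ReJK} with $T=H_+$, $W=\tau V_+$, and $d=2$. (If $S_0$ or $S_1$ is empty, the left-hand side of \eqref{quarter} is $I$.)
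\end{proof}

The two orientations are recombined by an algebraic lemma.

\begin{lem}\label{combine}
Let $K_+$ and $K_-$ be commuting symmetries on $\cH$, and let $Q=\frac12(I+K_+K_-)$. Suppose that, for some $\kappa\in(0,1]$,
\begin{equation}\label{kappa}
\re\lal J_+K_+x,x\ral+\re\lal J_-K_-x,x\ral\ge2\kappa\|x\|^2
\end{equation}
for all $x\in\cH_A$ and all $x\in\cH_C$. Then $\|P-Q\|\le\sqrt{1-\kappa^2}$.
\end{lem}

\begin{proof}
The operator $Q$ is an orthogonal projection, and
\[
K_++K_-=2K_+Q,\qquad K_+-K_-=2K_+Q^\perp.
\]
For $x\in\cH_A$ we have $J_-x=J_+x$, so the left-hand side of \eqref{kappa} equals $2\re\lal K_+Qx,J_+x\ral$. Hence $\|Qx\|\ge\kappa\|x\|$. For $x\in\cH_C$ we have $J_-x=-J_+x$, and in the same way $\|Q^\perp x\|\ge\kappa\|x\|$. Thus $\|Q^\perp P\|$ and $\|QP^\perp\|$ are both at most $\sqrt{1-\kappa^2}$, and \eqref{max} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1} (i)]
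The assumption $\|B\|<\sqrt3/2$ means that $r<1$. By \eqref{split} and Lemma \ref{widen} with $\tau=1$, the commuting symmetries $K_\pm=\chi_\pm(H)$ satisfy \eqref{kappa} with $\kappa=\cos(\pi r/2)>0$. By Lemma \ref{combine}, the projection $Q=\frac12(I+\chi(H))$ obeys
\[
\|P-Q\|\le\sin\frac{\pi r}{2}<1.
\]
The function $\chi$ equals $1$ on $\cO_{1/2}(\sigma(A))$ and $-1$ on $\cO_{1/2}(\sigma(C))$. By \eqref{encl} these sets cover $\sigma(H)$, so $Q=\EE_H(\cO_{1/2}(\sigma(A)))$. Lemma \ref{graph} and \eqref{tan} now show that $\Ran Q$ is the graph of a solution $X$ satisfying \eqref{Xall}.

For $\|B\|<1/2$, estimate \eqref{Xsharp} follows from \eqref{PQ} and \eqref{tan}. For $\|B\|=1/2$, replace $V$ by $\tau V$ and let $\tau\uparrow1$. The corresponding projections converge to $Q$ in norm by \eqref{encl}, \eqref{sin}, and \eqref{max}. The sharpness of \eqref{Xsharp} is shown in Section \ref{sec:sharp}.
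\end{proof}

\section{A uniform norm estimate. Proof of Theorem 1 (ii)}\label{sec:norm}

Estimate \eqref{Xall} degenerates as $\|B\|\to\sqrt3/2$. We now show that the two rotations cannot both be close to $\pi/4$ on the same vector. This needs a substitute for Lemma \ref{bohr} at $w=1$. Put
\[
m(t)=\frac{\sin t-t\cos t}{t^3}=\frac12\int_0^1(1-\xi^2)\cos(\xi t)\,d\xi.
\]
The function $m$ is integrable on $\R$ and positive on $[-\pi,\pi]$. Its Fourier transform vanishes outside $(-1,1)$.

\begin{lem}\label{edge}
Under the assumptions of Lemma \ref{approx}, with $\|W\|\le1$, the function \eqref{g} satisfies
\[
\int_{-\pi}^{\pi}m(t)\bigl(g(t)-\cos t\bigr)\,dt\le0.
\]
\end{lem}

\begin{proof}
Let $f\in\mathcal T_w$ with $w\ge1$. Then $\int_\R mf\,dt=0$ and $f^2+f'^2\le w^2$. Using the identity
\[
2mf=-\Bigl(\frac{f\sin t}{t^2}\Bigr)'-\frac{f\cos t-f'\sin t}{t^2},
\]
we obtain
\[
\int_{-\pi}^\pi mf\,dt=-\int_{|t|>\pi}mf\,dt=\int_{|t|>\pi}\frac{f\cos t-f'\sin t}{2t^2}\,dt\le\frac w\pi.
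\]
For $f(t)=\cos t$ the integral equals $1/\pi$. Apply the inequality to the functions $g_N\in\mathcal T_{1+2/N}$ of Lemma \ref{approx}, and use dominated convergence.
\end{proof}

Next we extend the construction of $K_\pm$ to the critical value of $\|B\|$.

\begin{lem}\label{critical}
Let $\|B\|\le\sqrt3/2$. There are commuting symmetries $K_\pm$ that commute with $H$ and satisfy $\re(J_\pm K_\pm)\ge0$. For $\|B\|<\sqrt3/2$ one can take $K_\pm=\chi_\pm(H)$.
\end{lem}

\begin{proof}
By Lemma \ref{widen}, only the case $r=1$ needs proof. Let $\lambda\in\Lambda_\pm$ and $y\in\Ker(H-\lambda)$, and put $y'=(H_\pm-\lambda)y=-V_\pm y$. Lemma \ref{widen} gives $\|y'\|\ge\|y\|$, while $\|V_\pm\|=1$ gives $\|y'\|\le\|y\|$. Equality in both forces $(H_\pm-\lambda)^2y=y$ and $V_\pm^2y=y$. So for $\eps\in\{1,-1\}$ the vectors $y_\eps=\frac12(y+\eps y')$ satisfy
\[
H_\pm y_\eps=(\lambda+\eps)y_\eps,\qquad V_\pm y_\eps=-\eps y_\eps.
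\]
They belong to $\Ker(H-\lambda)$, their sum is $y$, and $J_\pm y_\eps=\chi_\pm(\lambda+\eps)y_\eps$. In particular, $\Ker(H-\lambda)$ is invariant under $J_\pm$. For $0\le\tau<1$,
\[
\chi_\pm(H_\pm+\tau V_\pm)y_\eps=\chi_\pm\bigl(\lambda+\eps(1-\tau)\bigr)y_\eps=J_\pm y_\eps.
\]

Let $\cN_\pm=\Ran\EE_H(\Lambda_\pm)$. Define $K_\pm$ to be $J_\pm$ on $\cN_\pm$ and $\chi_\pm(H)$ on $\cN_\pm^\perp$. These are symmetries commuting with $H$. They commute with each other, because on each of the subspaces $\cN_+$, $\cN_-$, and $(\cN_+\oplus\cN_-)^\perp$ at least one of them is a function of $H$. By the computation above and Lemma \ref{strong}, $K_\pm$ is the strong limit of $\chi_\pm(H_\pm+\tau V_\pm)$ as $\tau\uparrow1$. Hence \eqref{quarter} gives $\re(J_\pm K_\pm)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1} (ii)]
Let $K_\pm$ be as in Lemma \ref{critical}. We prove \eqref{kappa} with an absolute constant $\kappa\in(0,1/2]$. The projection $Q=\frac12(I+K_+K_-)$ commutes with $H$, so Lemmas \ref{combine} and \ref{graph} and formula \eqref{tan} then give the assertion with $M=1/\kappa$.

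The operator $\re(J_\pm K_\pm)$ commutes with $J_\pm$. Moreover, $J_-=J_+$ on $\cH_A$ and $J_-=-J_+$ on $\cH_C$. It therefore suffices to prove \eqref{kappa} for a unit vector $x$ that is an eigenvector of both $J_+$ and $J_-$. Put
\[
a_\pm=\re\lal J_\pm K_\pm x,x\ral\in[0,1].
\]
We may assume that $a_\pm<1$, since otherwise \eqref{kappa} holds with $\kappa=1/2$.

For unit vectors write $\angle(f,h)=\arccos\re\lal f,h\ral$; this is the geodesic distance on the unit sphere. If $T$ and $W$ are self-adjoint and $W$ is bounded, then
\begin{equation}\label{angle}
\angle\bigl(e^{\ri tT}f,e^{\ri t(T+W)}f\bigr)\le\|W\|\,|t|,
\end{equation}
because the curve $e^{-\ri tT}e^{\ri t(T+W)}f$ has speed at most $\|W\|$. In particular,
\[
\varphi_\pm(t):=\angle\bigl(e^{\ri tH_\pm}x,e^{\ri tH}x\bigr)\le|t|.
\]

\emph{Step 1: one orientation.} Fix a sign, and let $\Pi$ be the projection onto the eigenspace of $J_\pm$ that contains $x$. Up to sign, $\Pi K_\pm\Pi$ equals the nonnegative contraction $\Pi\re(J_\pm K_\pm)\Pi$. Hence $\|\Pi K_\pm x\|^2\le a_\pm<1$. Let $y$ be the normalization of $\Pi^\perp K_\pm x$, and let $\beta_\pm=\angle(K_\pm x,y)$. Then
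\begin{equation}\label{beta}
0\le\beta_\pm<\pi/2,\qquad\sin^2\beta_\pm\le a_\pm.
\end{equation}

The operators $T=\frac12K_\pm H_\pm K_\pm$ and $T'=\frac12H_\pm$ differ by $\frac12(V_\pm-K_\pm V_\pm K_\pm)$, which has norm at most $1$. By Lemma \ref{widen}, the vectors $K_\pm x$ and $y$ lie in spectral subspaces of $T$ and $T'$, respectively, associated with sets at distance at least $1$. So Lemma \ref{edge} gives
\begin{equation}\label{test}
\int_{-\pi/2}^{\pi/2}m(2t)\Bigl(\re\lal K_\pm e^{\ri tH_\pm}x,e^{\ri tH_\pm}y\ral-\cos2t\Bigr)dt\le0.
\end{equation}
Since $K_\pm$ commutes with $e^{\ri tH}$, the triangle inequality and \eqref{angle} yield
\[
\angle\bigl(K_\pm e^{\ri tH_\pm}x,e^{\ri tH_\pm}y\bigr)\le\varphi_\pm(t)+\beta_\pm+|t|.
\]
For $|t|\le\pi/2$ we have $\varphi_\pm(t)+|t|\le\pi$. The real part in \eqref{test} is thus at least $\cos(\varphi_\pm(t)+|t|)-\beta_\pm$, and
\begin{equation}\label{lower}
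\beta_\pm\int_{-\pi/2}^{\pi/2}m(2t)\,dt\ge\int_{-\pi/2}^{\pi/2}m(2t)\bigl(\cos(\varphi_\pm(t)+|t|)-\cos2t\bigr)\,dt.
\end{equation}
The integrand on the right is nonnegative.

\emph{Step 2: both orientations.} Since $J^2=I$ and $J$ commutes with $H_0$,
\[
e^{\ri tH_+}+e^{\ri tH_-}=2\cos(t/2)\,e^{\ri tH_0}.
\]
Together with \eqref{angle} for $H_0$ and $V$, this gives
\[
\cos\varphi_+(t)+\cos\varphi_-(t)\ge2\cos\frac t2\cos\frac{\sqrt3\,t}{2},\qquad|t|\le\pi/2.
\]
Hence, for each such $t$,
\[
\min\{\varphi_+(t),\varphi_-(t)\}\le\varphi_0(t):=\arccos\Bigl(\cos\frac t2\cos\frac{\sqrt3\,t}{2}\Bigr).
\]
Now $\cos\varphi_0(t)=\frac12(\cos\mu t+\cos\nu t)$, where $\mu,\nu=(\sqrt3\pm1)/2$ and $\mu^2+\nu^2=2$. The function $s\mapsto\cos\sqrt s$ is strictly convex on $[0,\pi^2]$. Therefore $\varphi_0(t)<|t|$ for $0<|t|\le\pi/2$, and the absolute constant
\[
\beta_0=\frac{\int_{-\pi/2}^{\pi/2}m(2t)\bigl(\cos(\varphi_0(t)+|t|)-\cos2t\bigr)\,dt}{2\int_{-\pi/2}^{\pi/2}m(2t)\,dt}
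\]
lies in $(0,1]$. Adding the two inequalities \eqref{lower} gives $\beta_++\beta_-\ge2\beta_0$. By \eqref{beta}, $a_++a_-\ge\sin^2\beta_0$. This is \eqref{kappa} with $\kappa=\frac12\sin^2\beta_0$.
\end{proof}

\section{Sharpness. Proof of Theorem 1 (iii)}\label{sec:sharp}

We start from the $4\times4$ matrix of \cite[Example 1.5]{KMM07}, in which a gap closes at $\|B\|=\frac{\sqrt3}{2}d$. We enlarge its eigenspaces and then dissolve the eigenvalues into simple continuous spectrum.

\begin{proof}[Proof of Theorem \ref{thm:1} (iii)]
Let $\cH_A$ and $\cH_C$ be two copies of $\C\oplus\ell^2\oplus\ell^2$, and put
\[
A_0=0\oplus2I\oplus\tfrac52I,\qquad
C_0=(-1)\oplus I\oplus\bigl(-\tfrac32I\bigr),\qquad
B_0=\tfrac{\sqrt3}{2}\oplus\tfrac{\sqrt3}{2}I\oplus0.
\]
Then $\dist(\sigma(A_0),\sigma(C_0))=1$ and $\|B_0\|=\sqrt3/2$. Let $L$ be the block matrix \eqref{H} with these entries.

On the first summands of $\cH_A$ and $\cH_C$, the operator $L$ has the eigenvectors $e=(\frac{\sqrt3}{2},\frac12)$ and $e'=(-\frac12,\frac{\sqrt3}{2})$, with eigenvalues $\frac12$ and $-\frac32$. On the second summands it equals $\frac12$ on $\cE$ and $\frac52$ on $\cE'$, where
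\[
\cE=\bigl\{\bigl(-\tfrac12f,\tfrac{\sqrt3}{2}f\bigr):f\in\ell^2\bigr\},\qquad
\cE'=\bigl\{\bigl(\tfrac{\sqrt3}{2}f,\tfrac12f\bigr):f\in\ell^2\bigr\}.
\]
Denote the third summands by $\cH_A'$ and $\cH_C'$. Then $\cH$ is the orthogonal sum of the eigenspaces
\[
\cL_1=\C e'\oplus\cH_C',\qquad\cL_2=\C e\oplus\cE,\qquad\cL_3=\cE'\oplus\cH_A'
\]
of $L$, with eigenvalues $-\frac32$, $\frac12$, and $\frac52$.

Identify each $\cL_k$ unitarily with $L^2(0,1)$. For $k=3$, do this so that $\cE'$ becomes the closed span of the functions $e^{2\pi\ri n^2t}$, $n\ge1$. Let $Y$ act on each $\cL_k$ as multiplication by $t$. For $0<\eps<1/2$ put $H=L+\eps Y$, and let $A$, $B$, $C$ be the entries of $H$. Then
\[
\dist(\sigma(A),\sigma(C))\ge1-2\eps,\qquad\|B\|\le\tfrac{\sqrt3}{2}+\eps,
\]
so $\|B\|<c\,\dist(\sigma(A),\sigma(C))$ for small $\eps$.

Suppose that \eqref{Ric} has a bounded solution $X$. The operator $H$ is unitarily equivalent to multiplication by the independent variable in $L^2$ of a union of three disjoint intervals. Its reducing subspace $\cG=\cG(X)$ therefore has the form
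\[
\cG=L^2(S_1)\oplus L^2(S_2)\oplus L^2(S_3)
\]
with measurable sets $S_k\subset(0,1)$. Since $\cG$ is a graph and $\cG^\perp=\{(-X^*h)\oplus h:h\in\cH_C\}$,
\begin{equation}\label{transv}
\cG\cap\cH_C=\{0\},\qquad\|u\|^2\le(1+\|X\|^2)\|P^\perp u\|^2\quad\text{for }u\in\cG^\perp.
\end{equation}

If $S_1$ had positive measure, the infinite-dimensional space $L^2(S_1)$ would contain a nonzero vector orthogonal to $e'$. Such a vector lies in $\cH_C$, contrary to \eqref{transv}. Hence $S_1$ is a null set, and $e'\in\cG^\perp$.

Next, let $u\in\cL_3\cap\cG^\perp$, with Fourier coefficients $\hat u(k)$. The vectors $u_j=e^{2\pi\ri jt}u$ also lie in $\cG^\perp$. Since $P^\perp$ vanishes on $\cH_A'$,
\[
\|P^\perp u_j\|^2\le\sum_{n\ge1}|\hat u(n^2-j)|^2.
\]
Any $N$ consecutive integers include at most $\sqrt N$ positive squares. Summing \eqref{transv} over $j=1,\dots,N$ therefore gives
\[
N\|u\|^2\le(1+\|X\|^2)\sqrt N\,\|u\|^2
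\]
for all $N$, so $u=0$. Thus $\cE'\subset\cL_3\subset\cG$.

Finally, consider $S_2$. If it is a null set, then $\cG^\perp$ contains both $e$ and $e'$, and hence a nonzero vector of $\cH_A$. If it has positive measure, then $\cG$ contains a nonzero vector of $\cL_2$ orthogonal to $e$, that is, a vector $(-\frac12f,\frac{\sqrt3}{2}f)\in\cE$ with $f\ne0$. Since $(\frac{\sqrt3}{2}f,\frac12f)\in\cE'\subset\cG$, it follows that $(0,f)\in\cG\cap\cH_C$. Both cases contradict \eqref{transv}.
\end{proof}

One family of examples settles the remaining assertions.

\begin{proof}[Sharpness of \eqref{Xsharp}, \eqref{PQ}, and \eqref{sin}]
Let $H_0=-\ri\,d/dt$ in $L^2(\R/2\pi\Z)$, and let $P=\EE_{H_0}(2\Z)$. Then $J=2P-I$ is translation by $\pi$. The parts $A$ and $C$ of $H_0$ in $\Ran P$ and $\Ran P^\perp$ have spectra $2\Z$ and $2\Z+1$, so $d=1$.

For $0\le v\le1$ let $\psi$ be the $2\pi$-periodic function with $\psi(t)=v(\pi/2-|t|)$ for $|t|\le\pi$. Let $V$ be multiplication by $\psi'$. Then $\|V\|=v$, and $V$ is off-diagonal because $\psi(t+\pi)=-\psi(t)$. Moreover,
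\[
H=H_0+V=e^{-\ri\psi}H_0e^{\ri\psi},\qquad Q:=\EE_H(2\Z)=e^{-\ri\psi}Pe^{\ri\psi}.
\]
Hence $2Q-I=e^{-2\ri\psi}J$, and \eqref{JK} shows that $(P-Q)^2$ is multiplication by $\sin^2\psi$. This function is $\pi$-periodic, and $PQ^\perp P=P(P-Q)^2P$. Therefore
\[
\|PQ^\perp\|=\|P-Q\|=\sin\frac{\pi v}{2}.
\]
This gives equality in \eqref{sin} for $v\le1$ and in \eqref{PQ} for $v<1/2$. By \eqref{tan}, it also gives equality in \eqref{Xsharp} for $v\le1/2$.
\end{proof}

\begin{rem}
Estimates \eqref{Xsharp} and \eqref{PQ} cannot be improved for matrices either. In the last example, replace $V$ by its compression $V_N$ to the span of the $e^{\ri nt}$ with $|n|\le N$. Then $V_N$ is off-diagonal, $\|V_N\|\le v$, and the perturbation acts in a finite-dimensional reducing subspace of $H_0$. By Lemma \ref{strong}, the projections $Q_N=\EE_{H_0+V_N}(\cO_{1/2}(2\Z))$ converge strongly to $Q$. So $\liminf\|P-Q_N\|\ge\sin(\pi v/2)$.

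The condition $\|W\|<d/2$ in Theorem \ref{thm:2} is also optimal. For $T=\mathrm{diag}(0,1)$, $S_0=\{0\}$, and $W=\mathrm{diag}(\frac12,-\frac12)$, the left-hand side of \eqref{PQ} equals $1$.
\end{rem}

\begin{rem}
By \eqref{Xsharp}, equation \eqref{Ric} has a strictly contractive solution when $\|B\|<d/2$. The constant $1/2$ is best possible for this property. Take the last example with $1/2\le v<1$. Let $X'$ be a solution with $\|X'\|<1$, and let $K'$ be the reflection in $\cG(X')$. By \eqref{tan} and \eqref{JK}, $\re(JK')$ is strictly positive. The eigenvalues of $H$ are simple, so its eigenvectors $f_n=e^{-\ri\psi}e^{\ri nt}$ are eigenvectors of $K'$. Since
\[
\lal Jf_n,f_n\ral=(-1)^n\frac{\sin\pi v}{\pi v}\|f_n\|^2,
\]
we must have $K'f_n=(-1)^nf_n$. Thus $\cG(X')=\Ran Q$ and $\|X'\|=\tan(\pi v/2)\ge1$, a contradiction.
\end{rem}

\begin{rem}\label{open}
For $d/2<\|B\|<\frac{\sqrt3}{2}d$, the last example shows that the solution in Theorem \ref{thm:1} (i) can have norm $\tan(\pi\|B\|/(2d))$. The upper bound proved here is the smaller of $M$ and the right-hand side of \eqref{Xall}, and we have made no attempt to optimize $M$. Whether \eqref{Xsharp} remains valid in this range is left open.
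\end{rem}

\end{document}
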